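\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Osheaf}{\mathcal{O}}
\newcommand{\Graph}{\mathcal{G}}
\newcommand{\Xt}{\widetilde{X}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Hall Graph and Calabi-Yau Threefolds with\\
Hodge Numbers (1,1) and Fundamental Group $\Z_{13}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Three families of projective Calabi-Yau threefolds with $h^{11}=h^{21}=1$ and
fundamental group $\Z_{13}$ are obtained by conifold transitions from a rigid
quotient of the complex $3$-ball. Their universal covers have
$h^{11}=h^{21}=1$ as well. The degrees of the six threefolds are $19$, $47$,
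$105$, $247$, $611$, and $1365$.
\end{abstract}

\tableofcontents

\section{Introduction}

Calabi-Yau threefolds become scarce as their Hodge numbers decrease, and most
of the known examples near the tip of the Hodge plot come from free quotients
of complete intersections~\cite{CCM}. Here and below, a Calabi-Yau threefold is
a smooth \emph{projective} threefold with trivial canonical bundle and
$h^{10}=h^{20}=0$. If it is to have a complex structure modulus at all, then
the least one can ask for is
\begin{equation}
  h^{11}=h^{21}=1 .
\end{equation}
Braun~\cite{Braun} reached this value with three quotients of a single toric
hypersurface, the one associated with the 24-cell; see also~\cite{BCO}. Their
fundamental groups are non-abelian of order $24$, and their common universal
cover has Hodge numbers $(20,20)$. More recently, Lee~\cite{Lee} obtained
simply connected complex threefolds with trivial canonical bundle and Hodge
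numbers $(1,1)$ by smoothing normal crossing varieties. Those are shown to be
Moishezon, but not to be projective. As far as we know, Braun's three families
have remained the only projective examples in the literature.

In this paper we construct six more. We will prove the following.
\begin{quote}
  \emph{There are Calabi-Yau threefolds $X_1$, $X_2$, $X_3$ with
  $h^{11}=h^{21}=1$ and $\pi_1(X_i)=\Z_{13}$ whose ample generators $J$ satisfy}
  \begin{equation}
    \label{eq:main}
    (J^3,\; c_2\cdot J)=(19,10),\quad (47,14),\quad (105,18).
  \end{equation}
  \emph{Their universal covers $\Xt_i$ also have $h^{11}=h^{21}=1$. No two of
  these six threefolds are homotopy equivalent, and none of them is homotopy
  equivalent to one of Braun's.}
\end{quote}
Thus the minimal non-rigid Hodge numbers occur with a cyclic fundamental group,
and they can persist on the covering space. The group is of interest by itself,
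since we know of no earlier Calabi-Yau threefold whose fundamental group has an
element of order $13$. The rigid case $(1,0)$ is not treated here.

The toric divisors on Braun's covering space meet along the edge graph of the
24-cell, in which the neighbors of a vertex form a cube. Our plan is to replace
the cube by the Petersen graph, which is the incidence graph of the lines on
the del Pezzo surface of degree $5$. That surface is a quotient of the
$2$-ball~\cite{Shimura,YY}. The analogous quotient of the $3$-ball turns out to
be a rigid Calabi-Yau threefold containing $65$ copies of the surface, with a
free $\Z_{13}$ action. After dividing by $\Z_{13}$, one can contract four
rational curves and smooth the resulting nodes. Calabi-Yau models of other ball
quotients were found by Freitag and Salvati Manni~\cite{FSM}, and the last step
is the conifold transition of Clemens and Friedman~\cite{Clemens,Friedman}.

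Section~\ref{sec:graph} describes the graph that takes the place of the
24-cell. In Section~\ref{sec:ball} we construct the ball quotient and its group
action, and show that its canonical bundle is trivial. Section~\ref{sec:CY}
carries out the three transitions, and Section~\ref{sec:cover} deals with the
covering spaces. Two lattice facts and the rigidity of the ball quotient are
proved in the appendices. Every computation can be checked by hand.

\section{The Hall Graph}
\label{sec:graph}

The vertices of the Petersen graph are the ten pairs in $\{1,\dots,5\}$, two of
them being adjacent if they are disjoint. A graph is \emph{locally Petersen} if
the neighbors of each vertex induce a Petersen graph. Hall~\cite{Hall} proved
that there are exactly three connected locally Petersen graphs up to
isomorphism, and that they have $21$, $63$, and $65$ vertices. The last one is
the Hall graph $\Graph$, also named after Doro.

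We need an explicit model. Take vertices $A_j$, $B_j$, $B'_j$, $C_j$, $C'_j$
with $j\in\Z_{13}$, and join two of them if the difference of their indices is
listed in Table~\ref{tab:graph}. This graph is connected. It is invariant under
the shift $j\mapsto j+1$ and under the map $\sigma$ that multiplies all indices
by $5$ while exchanging $B\leftrightarrow B'$ and $C\leftrightarrow C'$.
Table~\ref{tab:links} identifies the neighbors of $A_0$, $B_0$, and $C_0$ with
the Petersen graph. By symmetry our graph is locally Petersen, so it is
$\Graph$. It has $325$ edges and $325$ triangles.

\begin{table}[ht]
  \centering
  \begin{tabular}{|c||c|c|c|c|c|}
    \hline
         & $A$ & $B$ & $B'$ & $C$ & $C'$ \\ \hline\hline
    $A$  & --- & $0,\pm1$ & $0,\pm5$ & $\pm5$ & $\pm1$ \\
    $B$  & $0,\pm1$ & $\pm1$ & $0$ & $0,\pm6$ & $0$ \\
    $B'$ & $0,\pm5$ & $0$ & $\pm5$ & $0$ & $0,\pm4$ \\
    $C$  & $\pm5$ & $0,\pm6$ & $0$ & $\pm3,\pm6$ & --- \\
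    $C'$ & $\pm1$ & $0$ & $0,\pm4$ & --- & $\pm2,\pm4$ \\ \hline
  \end{tabular}
  \caption{Index differences modulo $13$ of adjacent vertices.}
  \label{tab:graph}
\end{table}

\begin{table}[ht]
  \centering
  \begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
    \hline
    & 12 & 13 & 14 & 15 & 23 & 24 & 25 & 34 & 35 & 45 \\ \hline\hline
    $A_0$ & $C_5$ & $B'_0$ & $C'_{-1}$ & $B_1$ & $C'_1$ & $B_0$ & $B'_{-5}$ &
            $C_{-5}$ & $B_{-1}$ & $B'_5$ \\
    $B_0$ & $A_0$ & $C_0$ & $A_{-1}$ & $A_1$ & $C'_0$ & $C_6$ & $C_{-6}$ &
            $B_1$ & $B_{-1}$ & $B'_0$ \\
    $C_0$ & $B'_0$ & $C_6$ & $C_{-3}$ & $B_{-6}$ & $C_{-6}$ & $B_6$ & $C_3$ &
            $A_{-5}$ & $A_5$ & $B_0$ \\ \hline
  \end{tabular}
  \caption{The neighbors of $A_0$, $B_0$, and $C_0$. Two entries of a row are
    adjacent precisely if their column headings are disjoint.}
  \label{tab:links}
\end{table}

Two properties of $\Graph$ will be used later.
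\begin{enumerate}
\item[(G1)] \emph{Every group of automorphisms of order $13$ is conjugate to the
  group of shifts.} An automorphism of order $13$ that fixes a vertex also fixes
  its ten neighbors, and then all of $\Graph$, which is absurd. So a Sylow
  $13$-subgroup acts freely on the $65$ vertices and has order $13$. Now apply
  Sylow's theorem.
\item[(G2)] \emph{The complex obtained by filling in the triangles of $\Graph$
  is simply connected.} The $1$-skeleton of a connected covering is again
  locally Petersen, so it has at most $65$ vertices.
\end{enumerate}

\section{A Ball Quotient with \texorpdfstring{$\Z_{13}$}{Z13} Action}
\label{sec:ball}

\subsection{The Hermitian Lattice}

Let $\zeta=e^{2\pi i/5}$ and $R=\Z[\zeta]$, a principal ideal domain. Put
\begin{equation}
  \lambda=1-\zeta,\qquad
  \epsilon=\zeta+\zeta^{-1}=\tfrac12(\sqrt5-1),
\end{equation}
so that $R/\lambda=\F_5$ and $\epsilon$ is a unit congruent to $2$ modulo
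$\lambda$. For $n=2,3$, let $\Lambda_n$ be the free $R$-module with basis
$e_0,\dots,e_n$ and the unimodular Hermitian form
\begin{equation}
  h(x,y)=-\epsilon\, x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n .
\end{equation}
The form has signature $(n,1)$, and its Galois conjugate under
$\zeta\mapsto\zeta^2$ is positive definite. The negative lines in $\C^{n+1}$
make up the ball $\Ball^n$. Write $\Gamma_n$ for the unitary group of
$\Lambda_n$ and $\Gamma_n(\lambda)$ for the subgroup acting trivially on
$\Lambda_n/\lambda\Lambda_n$. Because the conjugate form is definite, these
groups are discrete and cocompact in $U(n,1)$~\cite[Ch.~4]{PR}. The space we
are going to study is
\begin{equation}
  Z=\Ball^3/\Gamma_3(\lambda).
\end{equation}

A \emph{root} is a lattice vector $r$ with $h(r,r)=1$, and its \emph{mirror} is
the hyperplane $r^\perp$ in the ball. The mirror determines the root up to a
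root of unity. It is fixed by the reflection of order $5$
\begin{equation}
  \rho_r(x)=x-\lambda\, h(x,r)\, r ,\qquad \rho_r\in\Gamma_n(\lambda).
\end{equation}
If two distinct mirrors meet, then their roots $r$, $r'$ span a positive
definite plane. All conjugates of the algebraic integer $h(r,r')$ then have
absolute value less than $1$, so $h(r,r')=0$. Hence mirrors can only meet at
right angles, a known feature of such arrangements~\cite{dGF}.

The case $n=2$ is classical. We will use the following theorem of Yamazaki and
Yoshida~\cite{YY}, which builds on work of Shimura~\cite{Shimura}; it is
restated in~\cite[Thm.~3.1]{Koike} and~\cite[\S6]{Kondo}.
\begin{quote}
  \emph{The quotient $\Ball^2/\Gamma_2(\lambda)$ is the del Pezzo surface of
  degree $5$, and the images of the mirrors are its ten lines. Reduction modulo
  $\lambda$ maps $\Gamma_2$ onto the orthogonal group $O(3,\F_5)$.}
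\end{quote}
We also need two facts that are proved in Appendix~\ref{sec:lattice}.
\begin{enumerate}
\item[(L1)] A totally positive definite unimodular Hermitian $R$-lattice of rank
  at most $3$ has an orthonormal basis.
\item[(L2)] The group $\Gamma_3$ acts transitively on the roots of $\Lambda_3$.
\end{enumerate}

\subsection{Fixed Points on the Ball}
\label{sec:fixed}

Suppose that $g\in\Gamma_3(\lambda)$ fixes a point $p\in\Ball^3$. Then $g$ has
finite order, and the operator $T=(1-g)/\lambda$ preserves $\Lambda_3$. So each
eigenvalue $\mu$ of $g$ is a root of unity for which $(1-\mu)/\lambda$ is an
algebraic integer, and this forces $\mu^5=1$. The eigenvalues of $T$ are
therefore among the five numbers $(1-\zeta^k)/\lambda$. The differences of
these numbers are units of $R$. Consequently the projectors onto the
eigenspaces are polynomials in $T$ with coefficients in $R$, and $\Lambda_3$ is
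the orthogonal direct sum of the eigenlattices of $g$. In particular, each
eigenlattice is unimodular.

One eigenspace contains the negative line $p$. The other eigenlattices are
orthogonal to $p$, so they are totally positive definite of rank at most $3$.
By (L1) they have orthonormal bases. It follows that $g$ is a scalar times a
product of powers of reflections whose mirrors pass through $p$.

The mirrors through $p$ are mutually orthogonal, so there are $m\le3$ of them.
We have shown that the stabilizer of $p$, modulo scalars, is the group $\Z_5^m$
generated by their reflections. In suitable local coordinates the quotient map
is
\begin{equation}
  \label{eq:local}
  (z_1,z_2,z_3)\longmapsto(z_1^5,\dots,z_m^5,\,z_{m+1},\dots,z_3).
\end{equation}
Thus $Z$ is smooth, and the images of the mirrors form a normal crossing
divisor $H\subset Z$.

Fix a torsion-free normal subgroup of finite index in $\Gamma_3(\lambda)$, and
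let $M$ be the quotient of $\Ball^3$ by it. This is a compact manifold with
ample canonical bundle, and $\pi:M\to Z$ is a finite Galois cover with local
form~\eqref{eq:local}. So $Z$ is projective, and the rational class
\begin{equation}
  \label{eq:eta}
  \eta=\tfrac14\big(K_Z+\tfrac45H\big),\qquad \pi^*\eta=\tfrac14K_M,
\end{equation}
is ample.

\subsection{The Branch Divisor}
\label{sec:branch}

By (L2), the finite group $\Gamma_3/\Gamma_3(\lambda)$ permutes the components
of $H$ transitively. Consider the component $S$ that comes from the mirror of
$e_3$. Roots in one $\Gamma_3(\lambda)$-orbit have inner product $1$ modulo
$\lambda$, so their mirrors are equal or disjoint. The stabilizer of our mirror
is $\Gamma_2(\lambda)\times\langle\rho_{e_3}\rangle$. Hence $S$ is smooth and
isomorphic to $\Ball^2/\Gamma_2(\lambda)$, the del Pezzo surface of degree $5$.
The mirrors that cross $e_3^\perp$ belong to the roots of $\Lambda_2$, so
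$H-S$ cuts out the ten lines on $S$. The sum of these lines is $-2K_S$.

Let $\Sigma$ be a component of $\pi^{-1}(S)$. The canonical class of a quotient
of $\Ball^n$ is represented by $n+1$ times the suitably normalized K\"ahler
form. As $\Sigma$ is totally geodesic in $M$, this gives
$K_\Sigma\equiv\frac34K_M|_\Sigma$. The map $\Sigma\to S$ is branched to order
$5$ along the lines, and so
\begin{equation}
  3\eta|_S\equiv K_S+\tfrac45(-2K_S)=-\tfrac35K_S .
\end{equation}
On the other hand, eq.~\eqref{eq:eta} and adjunction give
$4\eta|_S=-\frac35K_S-\frac15S|_S$. Numerical and linear equivalence agree on
$S$, and we find
\begin{equation}
  \label{eq:restrict}
  S|_S=K_S,\qquad H|_S=-K_S=5\eta|_S .
\end{equation}
It follows that $H$ is connected. Otherwise we could write $H=H_1+H_2$ with
$H_1H_2\eta=0$ and $H_i^2\eta>0$, which contradicts the Hodge index theorem on
a smooth surface in a multiple of $\eta$.

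To find the dual graph of $H$, reduce $h$ modulo $\lambda$ to the quadratic form
\begin{equation}
  q=3x_0^2+x_1^2+x_2^2+x_3^2
\end{equation}
on $\F_5^4$. Each component of $H$ has a \emph{label} $\pm v$ with $q(v)=1$,
namely the reduction of a root defining it. Components that meet have
orthogonal labels. The equation $q=1$ has $130$ solutions, of which $20$ have
$x_3=0$ and $6$ have $x_2=x_3=0$. By Witt's theorem the orthogonal group is
transitive on labels. So there are $65$ labels, each is orthogonal to $10$
others, and each orthogonal pair is orthogonal to $3$ others.

Since $\Gamma_2$ maps onto $O(3,\F_5)$, all ten labels orthogonal to $e_3$ occur
on components that meet $S$. The ten lines of $S$ therefore lie on ten
different components, one for each of these labels. Every line meets three
others, so two lines meet if and only if their labels are orthogonal. In
particular, two neighbors of $S$ meet if and only if their lines on $S$ do.
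This shows that the dual graph of $H$ is locally Petersen, with one line for
each edge and one triple point for each triangle.

The orthogonality graph of the $65$ labels is locally Petersen as well. Its
connected components all have the same size, which divides $65$, so by Hall's
theorem it is connected. Labeling maps the neighbors of a component onto the
neighbors of its label, and hence every label occurs. The dual graph of $H$
thus has at least $65$ vertices, and it must be the Hall graph. We write
\begin{equation}
  H=\sum_{x\in\Graph}S_x .
\end{equation}

\subsection{The Free Action}

The group $\Gamma_3/\Gamma_3(\lambda)$ is transitive on a set of $65$ elements,
so it has a subgroup $G\simeq\Z_{13}$. If a generator of $G$ fixed a point of
$Z$, then one of its lifts to $\Gamma_3$ would fix a point of the ball. That
lift would have finite order divisible by $13$. But no $4\times4$ matrix over
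$\Q(\zeta)$ has order $13$, because the $13$th cyclotomic polynomial has degree
$12$ and remains irreducible over $\Q(\zeta)$. Therefore $G$ acts freely on $Z$.

Every automorphism of a rational surface has a fixed point, so $G$ preserves
none of the $S_x$. By (G1) we can name the components so that $G$ acts by the
shifts of Section~\ref{sec:graph}.

\subsection{The Canonical Class}
\label{sec:canonical}

From eq.~\eqref{eq:restrict} and $K_S^2=5$ we get $H\eta^2=13$ and
$H^2\eta=65$. The Hodge index theorem on a smooth surface in a multiple of
$\eta$ now yields
\begin{equation}
  \label{eq:index}
  0<\eta^3\le\frac{(H\eta^2)^2}{H^2\eta}=\frac{13}{5}.
\end{equation}
The rational second cohomology of $Z$ injects into that of the surface. Hence
equality on the right holds only if $H\equiv5\eta$.

The free action forces equality. Let $Z_m$ be the set of points on exactly $m$
components of $H$. The complement of the lines in $S_x$ has Euler number $2$,
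and each line carries three triple points. So
\begin{equation}
  \chi(Z_1)=130,\qquad \chi(Z_2)=-325,\qquad \chi(Z_3)=325 .
\end{equation}
Hirzebruch proportionality~\cite{Hirzebruch} says that $c_3=\frac1{16}c_1^3$ on
a smooth compact quotient of $\Ball^3$. Applied to $M$, it gives
\begin{equation}
  -4\eta^3=\frac{\chi(M)}{\deg\pi}=\sum_{m=0}^3\frac{\chi(Z_m)}{5^m}
  =\chi(Z_0)+\frac{78}{5}.
\end{equation}
Consequently
\begin{equation}
  \chi(Z)=\chi(Z_0)+130=\frac{572}{5}-4\eta^3 ,
\end{equation}
and eq.~\eqref{eq:index} confines this number to the range
$104\le\chi(Z)<115$. Since $G$ acts freely, it is also a multiple of $13$.
Hence $\chi(Z)=104$ and $\eta^3=\frac{13}5$. We conclude that $H\equiv5\eta$ is
ample, and by eq.~\eqref{eq:eta} that $K_Z\equiv0$.

The components of $H$ are simply connected, their non-empty intersections are
connected, and the dual complex is simply connected by (G2). So $H$ is simply
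connected. The Lefschetz theorem applies to the ample divisor $H$, whose
complement is smooth and affine, and shows that $\pi_1(Z)=1$. A numerically
trivial line bundle on $Z$ is therefore trivial. Thus $K_Z=0$, and Serre
duality gives $h^{20}=h^{10}=0$.

The quotient
\begin{equation}
  W=Z/G
\end{equation}
has $h^{10}=h^{20}=0$ and holomorphic Euler characteristic zero. So the
holomorphic three-form descends, and $W$ is Calabi-Yau too. In
Appendix~\ref{sec:tangent} we show that $h^{21}(Z)=0$, which implies
$h^{21}(W)=0$. The Euler numbers $104$ and $8$ then determine $h^{11}$.
Altogether, we have found two rigid Calabi-Yau threefolds:
\begin{equation}
  \label{eq:ZW}
  \begin{aligned}
    Z:&\quad (h^{11},h^{21})=(52,0), & \pi_1(Z)&=1,\\
    W:&\quad (h^{11},h^{21})=(4,0), & \pi_1(W)&=\Z_{13}.
  \end{aligned}
\end{equation}

\section{The Calabi-Yau Threefolds}
\label{sec:CY}

\subsection{Lines and Divisors}

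An edge $xy$ of $\Graph$ corresponds to the line $\ell_{xy}=S_x\cap S_y$. It is
a $(-1)$-curve on both surfaces, so its normal bundle is
$\Osheaf(-1)\oplus\Osheaf(-1)$. It meets three further components, one for each
common neighbor $z_1,z_2,z_3$ of $x$ and $y$. For $D=\sum w_xS_x$ this gives
\begin{equation}
  \label{eq:degree}
  D\cdot\ell_{xy}=w_{z_1}+w_{z_2}+w_{z_3}-w_x-w_y .
\end{equation}
If the coefficients are constant on $G$-orbits, then $D$ descends to $W$. We
denote this divisor on $W$ by its five coefficients $(a,b,b',c,c')$ on the
orbits $A,B,B',C,C'$. The lines fall into $25$ orbits under $G$.
Table~\ref{tab:lines} lists them, as read off from Table~\ref{tab:links}.

\begin{table}[ht]
  \centering
  \begin{tabular}{|c|c|c|c|c||c|c|c|}
    \hline
    & edge & common neighbors & orbits & $D\cdot\ell$ & $D_1$ & $D_2$ & $D_3$ \\
    \hline\hline
    $\ell_1$ & $B_0C_0$ & $B'_0,\ C_{\pm6}$ & 1 & $b'-b+c$ & 0 & 2 & 2\\
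    $\ell_2$ & $C_{-3}C_3$ & $B_{\pm3},\ C_0$ & 1 & $2b-c$ & 2 & 0 & 2\\
    $\ell_3$ & $B'_0C_0$ & $A_{\pm5},\ B_0$ & 1 & $2a+b-b'-c$ & 2 & 0 & 0\\
    $\ell_4$ & $B_{-6}B_6$ & $A_{\pm6},\ C_0$ & 1 & $2a-2b+c$ & 0 & 2 & 0\\
    $\ell'_1$ & $B'_0C'_0$ & $B_0,\ C'_{\pm4}$ & 1 & $b-b'+c'$ & 2 & 2 & 2\\
    $\ell'_2$ & $C'_{-2}C'_2$ & $B'_{\pm2},\ C'_0$ & 1 & $2b'-c'$ & 0 & 0 & 2\\
    $\ell'_3$ & $B_0C'_0$ & $A_{\pm1},\ B'_0$ & 1 & $2a+b'-b-c'$ & 0 & 0 & 0\\
    $\ell'_4$ & $B'_{-4}B'_4$ & $A_{\pm4},\ C'_0$ & 1 & $2a-2b'+c'$ & 2 & 2 & 0\\
    \hline
    & $A_0B_0$ & $B_{\pm1},\ B'_0$ & 2 & $b+b'-a$ & 1 & 1 & 3\\
    & $A_0B_1$ & $B_0,\ C_{-5},\ C'_1$ & 4 & $c+c'-a$ & 1 & 3 & 3\\
    & $A_0C_5$ & $B_{-1},\ B'_5,\ C_{-5}$ & 4 & $b+b'-a$ & 1 & 1 & 3\\
    & $B_0C_6$ & $A_1,\ B_{-1},\ C_0$ & 4 & $a$ & 1 & 1 & 1\\
    & $C_0C_3$ & $A_{-5},\ C_{-3},\ C_6$ & 2 & $a$ & 1 & 1 & 1\\
    & $B_0B'_0$ & $A_0,\ C_0,\ C'_0$ & 1 & $a-b-b'+c+c'$ & 1 & 3 & 1\\
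    \hline
  \end{tabular}
  \caption{The $25$ orbits of lines. Each of the last six rows stands for the
    edge shown and its images under powers of $\sigma$. The last three columns
    are the degrees of the divisors in eq.~\eqref{eq:Di}.}
  \label{tab:lines}
\end{table}

The linear forms in the table have rank $4$, and their common kernel is spanned
by
\begin{equation}
  u=(0,1,-1,2,-2).
\end{equation}
Since $b_2(W)=4$, the five divisors span $H^2(W,\Q)$ and the lines span
$H_2(W,\Q)$. In particular $u\equiv0$, and every relation among the linear
forms is a relation among the rational homology classes of the lines.

We also have to know when two lines from the eight named orbits meet. Two lines
meet precisely if their edges are sides of one triangle, that is, if they have
disjoint column headings at a common vertex in Table~\ref{tab:links}. None of
the named edges ends at a vertex of type $A$. At the other vertices the
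headings are
\begin{equation}
  \begin{aligned}
    \text{at }B_0:&\quad \ell_1:\ 13,\qquad \ell'_3:\ 23,\qquad
                         \ell_4:\ 34,\ 35,\\
    \text{at }C_0:&\quad \ell_1:\ 45,\qquad \ell_3:\ 12,\qquad
                         \ell_2:\ 13,\ 23,
  \end{aligned}
\end{equation}
and $\sigma$ takes care of $B'_0$ and $C'_0$. So the only incidences are those
of $\ell_1$ with $\ell_2,\ell_3$ and of $\ell'_1$ with $\ell'_2,\ell'_3$. In
particular, each named orbit consists of $13$ disjoint lines. Its image in $W$,
for which we use the same name, is a smooth rational curve with normal bundle
$\Osheaf(-1)\oplus\Osheaf(-1)$.

\subsection{Construction and Smoothness}
\label{sec:smooth}

Consider the three divisors
\begin{equation}
  \label{eq:Di}
  D_1=(1,1,1,0,2),\qquad D_2=(1,1,1,2,2),\qquad D_3=(1,2,2,2,2)
\end{equation}
on $W$. By Table~\ref{tab:lines}, each $D_i$ has degree zero on four of the
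$25$ curves and positive degree on the others. In each case the four curves are
pairwise disjoint, and they satisfy exactly one linear relation:
\begin{equation}
  \label{eq:relations}
  \begin{aligned}
    D_1:&\qquad \ell_1+\ell'_3=\ell_4+\ell'_2,\\
    D_2:&\qquad \ell_2+\ell'_3=\ell_3+\ell'_2,\\
    D_3:&\qquad \ell_3+\ell_4=\ell'_3+\ell'_4 .
  \end{aligned}
\end{equation}

Every other irreducible curve has positive degree. To see this, pull $D_i$ back
to $Z$ and take an irreducible curve $\Theta\subset Z$. There are two cases.
\begin{enumerate}
\item The curve is not contained in $H$. The divisors $D_1+\frac12u$, $D_2$, and
  $D_3$ have all coefficients at least $\frac12$. Therefore
  $D_i\cdot\Theta\ge\frac12H\cdot\Theta>0$, as $H$ is ample.
\item The curve lies on some $S_x$. The cone of curves of $S_x$ is generated by
  its lines, so $D_i\cdot\Theta\ge0$. If equality holds, then the class of
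  $\Theta$ is a positive combination of lines of degree zero. These are
  disjoint, so $\Theta^2<0$ on $S_x$. The only irreducible negative curves on a
  del Pezzo surface are its lines, so $\Theta$ is one of the lines of degree
  zero.
\end{enumerate}
In particular, $D_i$ is nef.

Next we compute its intersection numbers. On $Z$, eq.~\eqref{eq:restrict} gives
\begin{equation}
  D|_{S_x}=\sum_{y\text{ adjacent to }x}\big(w_y-\tfrac12w_x\big)\,\ell_{xy},
  \qquad
  c_2(Z)\cdot S_x=\chi(S_x)-K_{S_x}^2=2 .
\end{equation}
On $W$ we therefore have $c_2\cdot D=2(a+b+b'+c+c')$ and
\begin{equation}
  D^3=\sum_{xy}\Big(w_xw_y-\tfrac12(w_x-w_y)^2\Big)\,D\cdot\ell_{xy},
\end{equation}
where the sum runs over the $25$ orbits of edges. Writing first the total from
the eight named orbits, and then the contributions of the last six rows of
Table~\ref{tab:lines}, we get
\begin{equation}
  \label{eq:cubes}
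  \begin{aligned}
    D_1^3&=4+(2+4+2+2+4+1)=19, & c_2\cdot D_1&=10,\\
    D_2^3&=10+(2+12+6+6+8+3)=47, & c_2\cdot D_2&=14,\\
    D_3^3&=32+(9+18+18+16+8+4)=105, & c_2\cdot D_3&=18 .
  \end{aligned}
\end{equation}
As a check, the Riemann--Roch numbers $\frac16D_i^3+\frac1{12}c_2\cdot D_i$ are
the integers $4$, $9$, and $19$.

So $D_i$ is nef and big. By the base point free theorem~\cite[Thm.~3.3]{KM}, it
is the pull-back of an ample Cartier divisor under a birational morphism
$W\to\overline W_i$ onto a normal projective threefold. This morphism contracts
exactly the four curves in eq.~\eqref{eq:relations}, and each of them becomes
an ordinary double point. We now apply the smoothing theorem of Friedman,
Kawamata, and Tian~\cite{Friedman,Kawamata,Tian}.
\begin{quote}
  \emph{Let $\Theta_1,\dots,\Theta_k$ be disjoint smooth rational curves with
  normal bundle $\Osheaf(-1)\oplus\Osheaf(-1)$ on a Calabi-Yau threefold.
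  Suppose that $\sum m_j[\Theta_j]=0$ in homology with complex coefficients,
  where every $m_j\ne0$. Then the nodal threefold obtained by contracting the
  curves deforms to a smooth threefold with trivial canonical bundle.}
\end{quote}
The relations~\eqref{eq:relations} involve all four curves. Hence
$\overline W_i$ has a smoothing, which we call $X_i$.

Nodes are rational singularities, so $H^1(\Osheaf)$ and $H^2(\Osheaf)$ vanish on
$\overline W_i$, and by semicontinuity they vanish on $X_i$. The vanishing of
$H^2(\Osheaf)$ also lets the ample line bundle on $\overline W_i$ extend to the
nearby fibers. This gives an ample class $J$ on $X_i$, so $X_i$ is a projective
Calabi-Yau threefold. The Hilbert polynomial of $J$ is that of $D_i$, and
therefore
\begin{equation}
  J^3=D_i^3,\qquad c_2(X_i)\cdot J=c_2(W)\cdot D_i .
\end{equation}

\subsection{Hodge Numbers}
\label{sec:hodge}

Topologically, a conifold transition replaces a neighborhood $S^2\times B^4$ of
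each contracted curve by $B^3\times S^3$~\cite{Clemens}. Both pieces and their
common boundary are simply connected, so the fundamental group does not change.
If there are $k$ curves and their classes span a space of dimension $r$, then
$\chi$ drops by $2k$ and $b_2$ drops by $r$.

In our case $k=4$ and $r=3$. Starting from eq.~\eqref{eq:ZW}, we obtain
$b_2(X_i)=1$ and $\chi(X_i)=0$. For each $i=1,2,3$ this means
\begin{equation}
  h^{11}(X_i)=h^{21}(X_i)=1,\qquad \pi_1(X_i)=\Z_{13}.
\end{equation}
The numbers $19$, $47$, and $105$ are cube-free, so $J$ generates
$H^2(X_i,\Z)$ modulo torsion. This establishes eq.~\eqref{eq:main}.

\section{The Covering Spaces}
\label{sec:cover}

The universal cover $\Xt_i$ is a simply connected Calabi-Yau threefold with
Euler number zero. It arises from $Z$ by the surgery of Section~\ref{sec:hodge}
along the $52$ lines that lie over the four contracted curves. So
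$b_2(\Xt_i)=52-r$, where $r$ is the dimension of the span of these lines in
$H_2(Z,\C)$. We will show that $r=51$.

Decompose the span under $G$. The invariant part has dimension $3$, by
eq.~\eqref{eq:relations}. Now let $\xi\ne1$ be a $13$th root of unity, put
$t_k=\xi^k+\xi^{-k}$, and consider the divisors with complex coefficients
\begin{equation}
  D=\sum_{j\in\Z_{13}}\xi^j
  \big(a\,S_{A_j}+b\,S_{B_j}+b'\,S_{B'_j}+c'\,S_{C'_j}\big).
\end{equation}
By eq.~\eqref{eq:degree}, their degrees on the representatives in
Table~\ref{tab:lines} are
\begin{equation}
  \begin{aligned}
    D\cdot\ell_1&=b'-b, & D\cdot\ell'_2&=t_2b'+(1-t_2)c',\\
    D\cdot\ell_2&=t_3b, & D\cdot\ell'_3&=t_1a+b'-b-c',\\
    D\cdot\ell_3&=t_5a+b-b',\qquad & D\cdot\ell'_4&=t_4(a-b')+c',\\
    D\cdot\ell_4&=t_6(a-b).
  \end{aligned}
\end{equation}
We claim that the four forms belonging to each $D_i$ are linearly independent.
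Note that $t_k\ne0$ and $t_jt_k=t_{j+k}+t_{j-k}$. In each case we set three of
the forms to zero and evaluate the fourth.
\begin{itemize}
\item For $D_1$, vanishing on $\ell_1,\ell_4,\ell'_3$ gives $b=b'=a$ and
  $c'=t_1a$. Then $D\cdot\ell'_2=(t_2-t_3)\,a$.
\item For $D_2$, vanishing on $\ell_2,\ell_3,\ell'_3$ gives $b=0$, $b'=t_5a$,
  and $c'=(t_1+t_5)a$. Then $D\cdot\ell'_2=(t_5-t_3)\,a$.
\item For $D_3$, vanishing on $\ell_3,\ell_4,\ell'_3$ gives $b=a$,
  $b'=(1+t_5)a$, and $c'=(t_1+t_5)a$. Then $D\cdot\ell'_4=(t_5-t_4)\,a$.
\end{itemize}
The numbers $t_1,\dots,t_6$ are distinct. So all four degrees vanish only if
$D=0$, which proves the claim.

Each of the twelve non-trivial characters of $G$ thus contributes $4$ to the
span, and
\begin{equation}
  r=3+12\cdot4=51,\qquad h^{11}(\Xt_i)=h^{21}(\Xt_i)=1 .
\end{equation}
Free quotients with the same Hodge numbers as their cover are known from the
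$(2,2)$ threefolds of Gross and Popescu~\cite{GP,BH}. Here the same thing
happens at $(1,1)$.

The pull-back of $J$ has degree $13J^3$. This is again cube-free, so the
pull-back generates $H^2(\Xt_i,\Z)$. Table~\ref{tab:final} collects the results.
The degree of the generator is a homotopy invariant up to sign, so the six
threefolds are pairwise distinct. Their fundamental groups separate them from
the three quotients in~\cite{Braun}.

\begin{table}[ht]
  \centering
  \begin{tabular}{c|cc|c|rr}
    & $h^{11}$ & $h^{21}$ & $\pi_1$ & $J^3$ & $c_2\cdot J$ \\ \hline
    $X_1$ & 1 & 1 & $\Z_{13}$ & 19 & 10\\
    $X_2$ & 1 & 1 & $\Z_{13}$ & 47 & 14\\
    $X_3$ & 1 & 1 & $\Z_{13}$ & 105 & 18\\ \hline
    $\Xt_1$ & 1 & 1 & $1$ & 247 & 130\\
    $\Xt_2$ & 1 & 1 & $1$ & 611 & 182\\
    $\Xt_3$ & 1 & 1 & $1$ & 1365 & 234
  \end{tabular}
  \caption{The six Calabi-Yau threefolds. In each row, $J$ is the ample
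    generator of $H^2$ modulo torsion.}
  \label{tab:final}
\end{table}

\appendix

\section{Unimodular Hermitian Lattices}
\label{sec:lattice}

In this appendix $E=\Q(\zeta)$ and $F=\Q(\sqrt5)$.

\subsection{Definite Lattices}

To prove (L1), let $\Lambda$ be totally positive definite and unimodular of rank
$n\le3$. Regard it as a $\Z$-lattice of rank $4n$ with the positive definite
form
\begin{equation}
  \langle x,y\rangle=\Tr_{E/\Q}\frac{h(x,y)}{\lambda\bar\lambda}.
\end{equation}
The different of $E$ is $(\lambda^3)$. So the dual lattice is
$\lambda^{-1}\Lambda$, and the determinant is $5^n$. Moreover
$\langle x,x\rangle=2\Tr_{F/\Q}\beta$ with $\beta=h(x,x)/\lambda\bar\lambda$.
Since $\lambda\bar\lambda$ generates the different of $F$, this is an even
integer.

Blichfeldt's bound~\cite{Blichfeldt} states that a lattice of even rank $2s$ and
determinant $d$ has a non-zero vector of norm at most
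$\frac2\pi\big((s+1)!\big)^{1/s}d^{1/2s}$. In our case it yields $x\neq0$ with
\begin{equation}
  \langle x,x\rangle\le\frac2\pi\,\big((2n+1)!\big)^{1/2n}\,5^{1/4}.
\end{equation}
For $n=1,2,3$ the right-hand side is less than $2.34$, $3.16$, and $3.95$,
respectively. Hence $\langle x,x\rangle=2$, and the totally positive number
$\beta$ has trace $1$. Its norm is then at most $\frac14$, so the norm of
$h(x,x)$ from $F$ to $\Q$ is at most $\frac54$. Thus $h(x,x)$ is a totally
positive unit of $F$, that is, an even power of $\epsilon$. After rescaling $x$
we have $h(x,x)=1$. Then $\Lambda=Rx\oplus x^\perp$, and induction on $n$
finishes the proof.

\subsection{Transitivity on Roots}

Let $r\in\Lambda_3$ be a root. As $\Lambda_3=Rr\oplus r^\perp$, statement (L2)
follows once we know that $r^\perp\simeq\Lambda_2$. This is the usual class
number argument for indefinite forms. By Witt's theorem we can regard $r^\perp$
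as a unimodular lattice in $\Lambda_2\otimes E$. The only finite prime of $F$
that ramifies in $E$ is odd. At an unramified or odd prime, any two unimodular
lattices in the same Hermitian space are locally isometric~\cite{Jacobowitz}.
Therefore $r^\perp=g\Lambda_2$ for a finite adelic point $g$ of the unitary
group.

By Hilbert's Theorem 90, $\det g=\alpha/\bar\alpha$ for a finite id\`ele
$\alpha$ of $E$. Because $E$ has class number one, $\alpha$ is an element of
$E^\times$ times a unit id\`ele. We can therefore arrange $\det g=1$ by
multiplying $g$ with a rational diagonal unitary matrix on the left and an
integral one on the right. This does not change the isometry class of
$g\Lambda_2$.

The special unitary group of $\Lambda_2\otimes E$ is simply connected, and it is
non-compact at one real place. By strong approximation~\cite[Thm.~7.12]{PR}, its
rational points are dense in its finite adelic points. Hence
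$g\Lambda_2=g_0\Lambda_2$ for a rational isometry $g_0$, and
$r^\perp\simeq\Lambda_2$.

\section{Cohomology of the Tangent Bundle}
\label{sec:tangent}

Calabi and Vesentini~\cite{CV} proved that a smooth compact quotient of a ball
of dimension at least $2$ has no infinitesimal deformations. For the cover
$\pi:M\to Z$ of Section~\ref{sec:fixed} this means $H^1(M,TM)=0$.

In the coordinates of eq.~\eqref{eq:local}, the invariant vector fields are
generated by $z_j\partial_{z_j}$ for $j\le m$ and $\partial_{z_j}$ for $j>m$.
So the Galois-invariant direct summand of $\pi_*TM$ is the sheaf
$TZ(-\log H)$, and
\begin{equation}
  H^1\big(Z,\,TZ(-\log H)\big)=0 .
\end{equation}
This sheaf sits in the exact sequence
\begin{equation}
  0\longrightarrow TZ(-\log H)\longrightarrow TZ\longrightarrow
  \bigoplus_{x\in\Graph}\Osheaf_{S_x}(S_x)\longrightarrow0 .
\end{equation}
By eq.~\eqref{eq:restrict}, each summand on the right is the canonical bundle of
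a del Pezzo surface, and so has no first cohomology. Since $K_Z$ is trivial, we
conclude that
\begin{equation}
  h^{21}(Z)=h^1(Z,TZ)=0 .
\end{equation}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{CCM} P.~Candelas, A.~Constantin, and C.~Mishra, ``Calabi-Yau
threefolds with small Hodge numbers,'' arXiv:1602.06303.

\bibitem{Braun} V.~Braun, ``The 24-cell and Calabi-Yau threefolds with Hodge
numbers (1,1),'' arXiv:1102.4880.

\bibitem{BCO} V.~Braun, P.~Candelas, and X.~de la Ossa, ``Two one-parameter
special geometries,'' arXiv:1512.08367.

\bibitem{Lee} N.-H.~Lee, ``Some examples of Calabi-Yau threefolds with
$h^{1,1}=h^{1,2}=1$,'' preprint, as reviewed in \S2 of N.-H.~Lee, ``Updates on
Calabi-Yau manifolds from pairs of non-compact Calabi-Yau manifolds,''
arXiv:2608.07694.

\bibitem{Shimura} G.~Shimura, ``On purely transcendental fields of automorphic
functions of several variables,'' \emph{Osaka J. Math.} \textbf{1} (1964) 1--14.

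\bibitem{YY} T.~Yamazaki and M.~Yoshida, ``On Hirzebruch's examples of surfaces
with $c_1^2=3c_2$,'' \emph{Math. Ann.} \textbf{266} (1984) 421--431.

\bibitem{FSM} E.~Freitag and R.~Salvati Manni, ``Some ball quotients with a
Calabi-Yau model,'' arXiv:1204.3294.

\bibitem{Clemens} C.~H.~Clemens, ``Double solids,'' \emph{Adv. Math.}
\textbf{47} (1983) 107--230.

\bibitem{Friedman} R.~Friedman, ``Simultaneous resolution of threefold double
points,'' \emph{Math. Ann.} \textbf{274} (1986) 671--689.

\bibitem{Hall} J.~I.~Hall, ``Locally Petersen graphs,'' \emph{J. Graph Theory}
\textbf{4} (1980) 173--187.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic Groups and Number
Theory}, Academic Press, 1994.

\bibitem{dGF} O.~de Gaay Fortman, ``Hyperbolic geometry and real moduli of five
points on the line,'' arXiv:2111.06381.

\bibitem{Koike} K.~Koike, ``On the family of pentagonal curves of genus 6 and
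associated modular forms on the ball,'' arXiv:math/0009200.

\bibitem{Kondo} S.~Kond\=o, ``The moduli space of 5 points on $\mathbb{P}^1$ and
K3 surfaces,'' arXiv:math/0507006.

\bibitem{Hirzebruch} F.~Hirzebruch, ``Automorphe Formen und der Satz von
Riemann-Roch,'' in \emph{Symposium Internacional de Topolog\'ia Algebraica},
Mexico City, 1958, 129--144.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic
Varieties}, Cambridge University Press, 1998.

\bibitem{Kawamata} Y.~Kawamata, ``Unobstructed deformations: a remark on a paper
of Z.~Ran,'' \emph{J. Algebraic Geom.} \textbf{1} (1992) 183--190.

\bibitem{Tian} G.~Tian, ``Smoothing 3-folds with trivial canonical bundle and
ordinary double points,'' in \emph{Essays on Mirror Manifolds}, International
Press, 1992, 458--479.

\bibitem{GP} M.~Gross and S.~Popescu, ``Calabi-Yau threefolds and moduli of
abelian surfaces I,'' \emph{Compositio Math.} \textbf{127} (2001) 169--228.

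\bibitem{BH} L.~Borisov and Z.~Hua, ``On Calabi-Yau threefolds with large
nonabelian fundamental groups,'' \emph{Proc. Amer. Math. Soc.} \textbf{136}
(2008) 1549--1551.

\bibitem{Blichfeldt} H.~F.~Blichfeldt, ``A new principle in the geometry of
numbers, with some applications,'' \emph{Trans. Amer. Math. Soc.} \textbf{15}
(1914) 227--235.

\bibitem{Jacobowitz} R.~Jacobowitz, ``Hermitian forms over local fields,''
\emph{Amer. J. Math.} \textbf{84} (1962) 441--465.

\bibitem{CV} E.~Calabi and E.~Vesentini, ``On compact, locally symmetric
K\"ahler manifolds,'' \emph{Ann. of Math.} \textbf{71} (1960) 472--507.

\end{thebibliography}

\end{document}
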